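\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}

\title[Banach principal series restricted to lattices]{On the irreducibility of $p$-adic Banach principal series restricted to lattices}
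\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F/\Q_p$ be finite. We show that the irreducibility criterion of Abe--Herzig for Banach principal series of $\GL_n(F)$ holds, for every $n$, even after restriction to an arbitrary lattice of $\SL_n(F)$, provided that the absolute value of the inducing character lies in an explicit region containing half of the Weyl chambers. In the antidominant chamber the restriction has infinite length. For $n=2$ this gives a complete answer. We also treat all split, simply connected, almost simple groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ and $C$ be finite extensions of $\Q_p$, let $\varpi_F$ be a uniformizer of $F$, and let $|\cdot|$ be the $p$-adic absolute value of $C$. We study representations of $G=\GL_n(F)$ on Banach spaces over $C$, in the sense of Schneider--Teitelbaum \cite{ST}. For $n\le 3$, Abe and Herzig \cite{AH3} determined exactly which Banach principal series of $G$ are topologically irreducible. Our aim is to show that their criterion often holds in a much stronger form, in which $n$ is arbitrary and $G$ is replaced by any lattice of $\SL_n(F)$. Here a \emph{lattice} is a discrete cocompact subgroup. Lattices exist for all $n$ and $F$ \cite{BoHa}, and for $n=2$ they are virtually free.

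Write $B$ for the group of upper-triangular matrices. A continuous $C^\times$-valued character $\chi=\chi_1\otimes\cdots\otimes\chi_n$ of the diagonal torus, viewed as a character of $B$, gives the Banach principal series
\[
(\Ind_B^G\chi)^\cts=\{f\colon G\to C\text{ continuous}\mid f(gb)=\chi(b)^{-1}f(g)\text{ for }g\in G,\ b\in B\},
\]
with the action by left translation. Following \cite{AH3}, a character of $F^\times$ is \emph{non-positive algebraic} if its inverse is a (possibly empty) product of $\Q_p$-embeddings $F\to\ov C$, with repetitions allowed.

\begin{thm}\label{thm:intro}
Let $n\ge2$, let $\Gamma$ be a lattice in $\SL_n(F)$, and put $a_i:=|\chi_i(\varpi_F)|$.
\begin{enumerate}
\item Suppose that $i<j$ whenever $a_i=\max_k a_k$ and $a_j=\min_k a_k$. Then $(\Ind_B^G\chi)^\cts|_\Gamma$ is reducible if and only if $\chi_i\chi_{i+1}^{-1}$ is non-positive algebraic for some $1\le i<n$.
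\item Suppose that $a_1<\dots<a_n$, or that $n\le 3$ and $a_1\le\dots\le a_n$. Then $(\Ind_B^G\chi)^\cts|_\Gamma$ has arbitrarily long chains of closed subrepresentations.
\end{enumerate}
\end{thm}

The hypothesis of (i) holds for exactly half of the $n!$ strict orderings of the $a_i$. Part (ii) shows that it cannot be dropped, and that it is optimal for $n=2$.

\begin{cor}
For $n=2$, the restriction of $(\Ind_B^G\chi)^\cts$ to a lattice of $\SL_2(F)$ is irreducible if and only if $|\chi_1\chi_2^{-1}(\varpi_F)|>1$ and $\chi_1\chi_2^{-1}$ is not non-positive algebraic.
\end{cor}

The earlier results known to us concern the action of $G$ rather than of $\Gamma$. The problem goes back to Schneider \cite[Conjecture 2.5]{Sch}, and \cite[Theorem 1.1]{AH3} solves it for $n\le3$. Sufficient conditions for irreducibility for general $n$ come from \cite{Oll}, \cite{OS}, \cite{BaHu} and \cite{AH}. In particular, Ban--Hundley \cite{BaHu} showed that $G$ always acts irreducibly when $a_1<\dots<a_n$, whereas by (ii) a lattice never does. Theorem~\ref{thm:intro} can be compared with the theorem of Cowling--Steger \cite{CS} that an irreducible unitary representation of a real simple Lie group stays irreducible on a lattice unless it is square integrable.

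For $n\ge3$ our answer is not complete, as we do not know what happens when neither hypothesis of Theorem~\ref{thm:intro} holds. For $n=3$ the undecided cases are $a_1\le a_3<a_2$ and $a_2<a_1\le a_3$.

Here is an outline of the proof of (i). Put $V:=(\Ind_B^G\chi)^\cts$. We rescale the action of a regular diagonal element to get a power-bounded operator $\tau$ on $V$. For large $m$, the vector $\tau^mf$ essentially depends only on the restriction of $f$ to a certain union $Y$ of Schubert cells. There is also a nonzero vector $e$ which, for every $m$, is a sum of translates of $\tau^me$ by elements of a fixed compact group. We first use this to obtain the criterion for $\SL_n(F)$ itself (Theorem~\ref{thm:G}), which we need for all $n$.

Now assume that $V$ is irreducible, and let $\mu\neq0$ be a linear form that kills a nonzero $\Gamma$-stable subspace $\pi$. By the ultrametric inequality we can compose a translate of $\mu$ with $\tau^m$ and obtain a nonzero limit $\nu$, which lives on $Y$. The hypothesis of (i) says that the highest root subgroup acts trivially on $Y$. Hence the closed set of all cosets $\Gamma g$ with $\nu(g^{-1}\pi)=0$ contains a unipotent orbit. By alternating between Ratner's theorem \cite{Rat} and further limits, we enlarge this set until it is the whole space, which is absurd. Contracting elements are used in a similar spirit in the factor theorems of Margulis \cite[Chapter IV]{Mar} and Dani \cite{Dani}, and limits of homogeneous orbits were studied by Mozes--Shah \cite{MS}.

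For (ii) we construct functions whose $\Gamma$-translates are orthogonal on the big cell. We separate their reductions by a finite difference operator.

\subsection{Notation}
From now on $\underline G$ is a split, simply connected, almost simple group over $F$, for example $\SL_n$. We put $G:=\underline G(F)$ and $K:=\underline G(\mathcal O_F)$, using a Chevalley model. Let $B=TU$ and $\ov B=T\ov U$ be the standard opposite Borel subgroups and $X:=G/B$. Lie algebras are denoted by gothic letters. Let $\Delta$ be the set of simple roots and $\theta$ the highest root. If there is only one root length, all roots count as long. We write $U_\alpha$ for the root subgroups and, for $\alpha\in\Delta$, $G_\alpha\cong\SL_2(F)$ for the group generated by $U_{\pm\alpha}$. Elements of the Weyl group $W$ are identified with fixed lifts in $K$, and $w_0$ is the longest element. The normalized absolute value of $F$ is $|\cdot|_F$, with $|\varpi_F|_F=q^{-1}$.

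We fix a continuous character $\chi\colon T\to C^\times$ and put $V:=(\Ind_B^G\chi)^\cts$ and $\chi_w(t):=\chi(w^{-1}tw)$. Define $\rho\colon G\to\R_{>0}$ by $\rho(kb):=|\chi(b)|^{-1}$ for $k\in K$, $b\in B$. The ratio $\rho(gg')/\rho(g')$ is bounded above and away from $0$ when $g$ stays in a compact set. For $f\in V$ the function $|f|/\rho$ descends to $X$, and its maximum $\|f\|$ is a $K$-invariant defining norm. We write $C_0(N)$ for the continuous $C$-valued functions on $N$ that vanish at infinity, and $C_c^\infty(N)$ for the locally constant ones with compact support. Irreducible always means topologically irreducible. The letter $R$ denotes positive constants, and $n$ is now an arbitrary integer index.

\section{Preliminaries}

\subsection{Norm estimates}
Choose a cocharacter $\xi$ of $T$ such that the integers $\langle\alpha,\xi\rangle$, for $\alpha>0$, are positive and distinct. Put $z:=\xi(p)$. For a subgroup $N$ of $U$ or $\ov U$ normalized by $T$, put $N_n:=z^n(N\cap K)z^{-n}$. If $y\in UwB/B$, then $z^ny\to wB$ as $n\to\infty$.

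Define $\lambda\in X^*(T)\otimes\R$ by $|\chi(\nu(\varpi_F))|=q^{\langle\lambda,\nu\rangle}$ for all cocharacters $\nu$. The number $|\chi_w(z)|$ is maximal exactly when $w\lambda$ is dominant. These $w$ form a coset $W_\chi=W_Lx$, where $P\supset B$ is a parabolic subgroup with standard Levi subgroup $L$, and where we take $x$ to be the \emph{longest} element of the coset. Put
\[
Y:=PxB/B=\bigsqcup_{w\in W_\chi}UwB/B,\qquad J:=U\cap x\ov Ux^{-1},\qquad H:=\ov U\cap x\ov Ux^{-1}.
\]
Let $\tau$ be the operator $\chi_x(z)^{-1}z$ on $V$. For $n\ge0$ put $c_n(gB):=|\chi_x(z)|^{-n}\rho(g)/\rho(z^ng)$. These functions on $X$ are locally constant, and
\begin{equation}\label{eq:cocycle}
\|\tau^nf\|=\max_X\, c_n|f|/\rho,\qquad c_{n+m}(y)=c_n(y)c_m(z^ny),\qquad c_1(wB)=|\chi_w(z)/\chi_x(z)|.
\end{equation}

\begin{lem}\label{lem:time}
There is $0<\vartheta<1$ with the following property. For every neighbourhood $\mathcal D$ of $\{wB\mid w\in W_\chi\}$ there is $R$ such that $c_n(y)\le R\vartheta^m$ for all $n\ge0$ and $y\in X$, where $m=\#\{0\le i<n\mid z^iy\notin\mathcal D\}$.
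\end{lem}

\begin{proof}
Embed $X$ equivariantly in a projective space and diagonalize $z$. The fixed points of $z$ in $X$ are the $wB$. At any other point there are two nonzero coordinates on which $z$ acts by different powers of $p$. The absolute value of their ratio is constant on a neighbourhood of that point, so every $z$-orbit meets this neighbourhood at most once. By compactness, the time that an orbit spends outside a given neighbourhood of the set of fixed points is uniformly bounded. We conclude by \eqref{eq:cocycle}, as $c_1$ is constant near $wB$, with value $1$ if $w\in W_\chi$ and with value $<1$ otherwise.
\end{proof}

As $x\lambda$ is orthogonal to the coroots of $L$, the character $|\chi_x|$ extends to a character $\psi\colon P\to\R_{>0}$. Define $\rho_P(gxb):=\psi(g)^{-1}|\chi(b)|^{-1}$ for $g\in P$, $b\in B$. Then $\rho_P(uw)=1$ for $u\in U$, $w\in W_\chi$. Let $\widehat V$ be the space of continuous functions $f\colon PxB\to C$ with $f(gb)=\chi(b)^{-1}f(g)$ such that $|f|/\rho_P$ vanishes at infinity on $Y$. It is a Banach space for $\|f\|_Y:=\sup|f|/\rho_P$, and $g\in P$ multiplies this norm by $\psi(g)$.

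\begin{lem}\label{lem:norm}\
\begin{enumerate}
\item The function $\rho/\rho_P$ vanishes at infinity on $Y$. Hence restriction gives a continuous map $V\to\widehat V$.
\item The operators $\tau^n$, $n\ge0$, are uniformly bounded, and $\limsup_n\|\tau^nf\|\le R\|f\|_Y$ for all $f\in V$.
\item We have $\rho(hx)\to\infty$ as $h\to\infty$ in $H$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c_\infty$ be $\rho/\rho_P$ on $Y$ and $0$ on $X\setminus Y$. For $y\in Y$ we have $c_n(y)=c_\infty(y)/c_\infty(z^ny)$ and $c_\infty(z^ny)\to1$. For $y\notin Y$ we have $c_n(y)\to0$ by Lemma~\ref{lem:time}. So $c_n\to c_\infty$ pointwise. The $c_n$ are uniformly bounded by the same lemma, hence $c_n\le Rc_k$ for all $k\le n\le\infty$.

If $y\notin Y$ and $\eps>0$, then $Rc_k<\eps$ near $y$ for some finite $k$. Therefore $\{c_\infty\ge\eps\}$ is closed in $X$, which proves (i). If $y_n\to y$ in $X$, then $\limsup c_n(y_n)\le Rc_k(y)$ for every $k$, and so $\limsup c_n(y_n)\le Rc_\infty(y)$. The same holds along subsequences. Applying this to points where the maximum in \eqref{eq:cocycle} is attained gives (ii).

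The closure of $HxB/B=\ov UxB/B$ contains $wB$ only if $w\ge x$. By the choice of $x$ we can thus take $\mathcal D$ such that $\mathcal D\cap HxB/B\subset H_0xB/B$. Let $h\in H\setminus H_m$. For large $n$ we have $z^{-n}hz^n\in K$, so $c_n(z^{-n}hxB)=\rho(hx)^{-1}$. As $z^{-i}hxB\notin\mathcal D$ for $1\le i\le m$, we get $\rho(hx)^{-1}\le R\vartheta^m$. This proves (iii).
\end{proof}

Define a function $e$ with support in the closure of $J_0HxB$ by $e(jhxb):=\chi(b)^{-1}$ for $j\in J_0$, $h\in H$, $b\in B$, and $e:=0$ elsewhere. By Lemma~\ref{lem:norm}(iii) it is a norm limit of its truncations, so $e\in V$. The function $\tau^ne$ has the same description with $J_n$ in place of $J_0$. Hence
\begin{equation}\label{eq:sum}
\tau^me=\sum_{j\in J_m/J_n}j\tau^ne\qquad(0\le m\le n).
\end{equation}

\subsection{Density lemmas}
For $w\in W$ put $U_w:=U\cap w\ov Uw^{-1}$. On $C_0(U_w)$ we let $U_w$ act by left translation and $T$ by conjugation. The first part of the next lemma, and the Bruhat filtration used after it, are Banach versions of arguments in the mod $p$ theory, see \cite{Vig} and the density lemmas of \cite{AH3}, \cite{AH}.

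\begin{lem}\label{lem:cell}
Let $N:=U_w$.
\begin{enumerate}
\item If $z^\Z\ltimes N$ acts by isometries on a Banach space $E$, then every nonzero continuous equivariant map $E\to C_0(N)$ is surjective.
\item A continuous linear form $\mu$ on $C_0(N)$ that is an eigenvector for $T$ is a multiple of evaluation at $1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) After scaling, the image of the unit ball of $E$ consists of $\mathcal O_C$-valued functions and has nonzero reduction $\mathcal M$ modulo the maximal ideal. A nonzero element of $\mathcal M$ is supported in some $N_n$, $n\in\Z$. As $N_n$ is pro-$p$, the span of its $N_n$-translates contains $1_{N_n}$. The translates and $z$-conjugates of $1_{N_n}$ span the reduction of the unit ball of $C_0(N)$. Successive approximation gives the surjectivity.

(ii) Otherwise $\mu(1_\Omega)\ne0$ for a compact open set $\Omega$ on which some root coordinate, say the one belonging to $\alpha$, does not vanish. Choose $t\in T$ close to $1$ such that $t$ stabilizes $\Omega$ and $\alpha(t)\in1+p\mathcal O_F$ has infinite order. Then $t$ fixes $\mu$. Let $p^s$ be the order of $\alpha(t)$ in $F^\times/(1+p^m\mathcal O_F)$. Using the class of the coordinate in this group, we split $\Omega$ into $p^s$ compact open sets that are permuted cyclically by $t$. So $|\mu(1_\Omega)|\le|p^s|\,\|\mu\|$. This is absurd, as $s\to\infty$ with $m$.
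\end{proof}

\begin{lem}\label{lem:orbit}
If $\chi\circ\beta^\vee\ne1$ for all $\beta\in\Delta$, then $\widehat V$ is an irreducible representation of $P$.
\end{lem}

\begin{proof}
Let $E\ne0$ be a closed $P$-stable subspace. Enumerate $W_\chi$ as $w_1,w_2,\dots$ by non-decreasing length. Then $Y_i:=\bigcup_{j\le i}Uw_jB/B$ is closed in $Y$. Let $E_i$ consist of the elements of $E$ that vanish on $Y_i$, with $E_0=E$. The map $E_{i-1}\to C_0(U_{w_i})$ sending $f$ to $u\mapsto f(uw_i)$ has kernel $E_i$. It is zero or surjective by Lemma~\ref{lem:cell}(i), where we twist the action of $z$ by $\chi_{w_i}(z)^{-1}$. If it is always surjective, then $E=\widehat V$. Otherwise let $i$ be the first index for which it is zero, and put $w:=w_i$. Every element of $\widehat V$ then agrees on $Y_{i-1}$ with an element of $E$. We have $i>1$, since $P$ is transitive on $Y$.

We claim that there are constants $d_j$ with
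\begin{equation}\label{eq:relation}
f(w)=\sum_{j<i}d_jf(w_j)\quad(f\in E),\qquad d_j\ne0\ \Longrightarrow\ \ell(w)=\ell(w_j)+\ell(w_j^{-1}w).
\end{equation}
Consider continuous linear forms $\mu$ on $E$ that vanish on $E_{i-1}$, are invariant under $U^w:=U\cap wUw^{-1}$, and transform under $T$ by $\chi_w$. Evaluation at $w$ is one of them. If $\mu\ne0$, take $j<i$ maximal with $\mu|_{E_{j-1}}\ne0$. By Lemma~\ref{lem:cell}(ii), applied to $E_{j-1}/E_j\cong C_0(U_{w_j})$, the form $\mu$ agrees on $E_{j-1}$ with a nonzero multiple of evaluation at $w_j$. This forces $\chi_{w_j}=\chi_w$ and $U^ww_jB=w_jB$. So evaluation at $w_j$ is itself a form of the kind considered, and we can subtract its multiple and continue. The inclusion $U^w\subset w_jUw_j^{-1}$ says that every positive root made negative by $w_j^{-1}$ is made negative by $w^{-1}$. This gives the equality of lengths and proves the claim. In particular $d_j\ne0$ implies $w_j<w$.

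As $i>1$, there is a simple root $\alpha$ of $L$ with $sw<w$, where $s:=s_\alpha$. If $w_j<w$ and $w_j\ne sw$, then $sw_j<w$ by the lifting property of the Bruhat order. So the compact set $G_\alpha w_jB/B$ lies in $Y_{i-1}\setminus\{swB\}$. Let $E'$ be the $G_\alpha$-stable space of all $f\in E$ that vanish on these sets. It contains an element with $f(sw)\ne0$. Let $d$ be the coefficient of $f(sw)$ in \eqref{eq:relation}. For $f\in E'$ and $u\in U_\alpha$ we get
\[
f(uw)=d\,f(usw)=d\,f(sw).
\]
As $U_\alpha wB$ is dense in $G_\alpha wB$, the group $U_\alpha$ acts trivially on the nonzero representation $E'|_{G_\alpha wB}$ of $G_\alpha$. Hence so does $G_\alpha$, and the elements of $E'$ are constant on $G_\alpha w$. It follows that $\chi_w\circ\alpha^\vee=1$ and $d\ne0$. By \eqref{eq:relation} the reflection $w^{-1}sw$ has length $1$. So $\beta:=-w^{-1}\alpha$ is simple and $\chi\circ\beta^\vee=1$, a contradiction.
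\end{proof}

For a function $\varphi$ on a subset $\Omega$ of $\ov U$, define $[\varphi](yb):=\varphi(y)\chi(b)^{-1}$ for $y\in\Omega$, $b\in B$, and $[\varphi]:=0$ outside $\Omega B$. Let $A$ be a $T$-stable algebraic subgroup of $x^{-1}Hx\subset\ov U$. By Lemma~\ref{lem:norm}(iii),
\[
V(A):=\{[\varphi]\mid\varphi\in C_c^\infty(\ov U/A)\}
\]
is contained in $V$. The next lemma inverts a Radon transform. Its proof concerns the span of thin tubes modulo powers of $p$, a theme that also occurs in work on the $p$-adic Kakeya problem \cite{Ars}.

\begin{lem}\label{lem:radon}
Let $\Sigma:=\{\beta\in\Delta\mid U_{-\beta}\subset A\}$, let $L_\Sigma$ be the corresponding standard Levi subgroup, and put $A':=\ov U\cap L_\Sigma\subset A$. If a closed subrepresentation $\pi$ of $V$ contains $V(A)$, then it contains $V(A')$.
\end{lem}

\begin{proof}
Let $\varphi_0\in C_c^\infty(\ov U/A')$ be $\Z$-valued. Its support lies in $\Omega_0A$ for some compact open $\Omega_0\subset\ov U$. Fix $\eps>0$. The set $\Omega:=\{y\in\Omega_0A\mid\rho(y)\le1/\eps\}$ is compact and open, and we view it as a subset of $X$. Let $\cF$ be the group of locally constant $\varphi\colon\Omega\to\Z$ such that $[\varphi]$ has distance at most $\eps$ from $\pi$. As $\|[\varphi_0]-[\varphi_0|_\Omega]\|\le\eps$, it suffices to show that $\varphi_0|_\Omega\in\cF$.

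For some $r$, the group $\cF$ contains all locally constant functions divisible by $p^r$. If $g\in K$ is close enough to $1$, then $g$ stabilizes $\Omega$ and $\|g^{-1}[\varphi]-[\varphi\circ g]\|\le\eps$ for all $\Z$-valued $\varphi$. So $\cF$ is stable under such $g$. Call a polynomial map $b\colon\ov U\to F^d$ \emph{good} if $(\phi\circ b)|_\Omega\in\cF$ for all locally constant $\phi\colon F^d\to\Z$. The quotient map $b_0\colon\ov U\to\ov U/A\cong F^{d_0}$ is good, since $V(A)\subset\pi$.

Let $b$ be good, let $Z\in\fr g$, and let $b'$ be the derivative of $b$ along the polynomial vector field defined by $Z$. We claim that $(b,b')$ is good. Choose a compact open subgroup $\Lambda\subset F^d$ containing $b'(\Omega)$. Let $\Psi$ be the group of locally constant $\sigma\colon\Lambda\to\Z$ such that $(\phi\circ b)(\sigma\circ b')\in\cF$ for all $\phi$. We have to show that every $\sigma$ lies in $\Psi$. Since $\Lambda$ is pro-$p$, all iterated differences of $\sigma$ of sufficiently high order are divisible by $p^r$. By induction on this order we may assume that $\sigma(\cdot+a)-\sigma\in\Psi$ for all $a\in\Lambda$.

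For $s\in F^d$ and $n\ge0$, define $\phi_1$ by $\phi_1(s+p^na):=\sigma(a)$ for $a\in\Lambda$ and $\phi_1:=0$ outside $s+p^n\Lambda$. We have $b(\exp(p^nZ)y)=b(y)+p^nb'(y)+O(p^{2n})$ uniformly on $\Omega$. So for large $n$ and all $s$, the group $\cF$ contains
\[
y\longmapsto\phi_1\big(b(\exp(p^nZ)y)\big)=1_{s+p^n\Lambda}(b(y))\;\sigma\big(b'(y)+p^{-n}(b(y)-s)\big).
\]
This differs from $(1_{s+p^n\Lambda}\circ b)(\sigma\circ b')$ by a finite sum of functions $(\phi\circ b)\big((\sigma(\cdot+a)-\sigma)\circ b'\big)$, which lie in $\cF$. On $b(\Omega)$ every $\phi$ is a $\Z$-linear combination of functions $1_{s+p^n\Lambda}$ with $n$ large. Hence $\sigma\in\Psi$, and the claim follows.

Thus every finite tuple of iterated derivatives of $b_0$ is good. Suppose that $y,y'\in\ov U$ are separated neither by $b_0$ nor by its iterated derivatives. Regard $b_0$ as a rational map on $\underline G$ that is right invariant under $B$. By Taylor expansion $b_0(gy)=b_0(gy')$ for $g$ near $1$, hence identically. So $y^{-1}y'$ lies in the stabilizer $Q\subset G$ of $b_0$ under right translation. This is a standard parabolic subgroup with $\ov U\cap Q\subset A$, and therefore $y^{-1}y'\in A'$. By compactness, $\varphi_0|_\Omega$ is a locally constant function of a good map. Hence it lies in $\cF$.
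\end{proof}

\subsection{The group \texorpdfstring{$\SL_2(F)$}{SL2(F)}}

\begin{lem}\label{lem:SL2}
Let $G=\SL_2(F)$, with positive root $\alpha$. Suppose that $|\chi(\alpha^\vee(\varpi_F))|>1$ and that $\chi\circ\alpha^\vee$ is not non-positive algebraic. Then $[1_{\ov U}]$ generates a dense subrepresentation of $V$.
\end{lem}

\begin{proof}
Put $\eta:=(\chi\circ\alpha^\vee)^{-1}$ and $\eta(0):=0$. Using first columns, we identify $V$ with the continuous functions on $F^2\setminus\{0\}$ such that $f(tv)=\eta(t)f(v)$. We restrict them to the vectors $(s,1)$. Then $[1_{\ov U}]$ becomes the function $\eta$ on $F$, the group $U$ acts by translations, and $C_0(F)$ embeds continuously in $V$. Let $\pi$ be the closed subrepresentation generated by $\eta$. For $h_1,\dots,h_d\in F$ it contains
\[
s\longmapsto\sum_{I\subset\{1,\dots,d\}}(-1)^{|I|}\eta(s+h_I),\qquad h_I:=\sum_{i\in I}h_i.
\]
Write $\eta(s+h_I)=\eta(s)\eta(1+h_I/s)$. As $\eta$ is $\Q_p$-analytic near $1$, the sum is $O\big(|\eta(s)|\,|s|_F^{-d/[F:\Q_p]}\big)$ for $s\to\infty$. So it lies in $C_0(F)$ if $d$ is large.

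If the sum vanished for all $h_i$, then the continuous function $\eta$ would be a polynomial on the $\Q_p$-vector space $F$. By linear independence of characters it would be a monomial in the embeddings $F\to\ov C$, which we excluded. Hence $\pi\cap C_0(F)\ne0$, and $\pi\supset C_0(F)$ by Lemma~\ref{lem:cell}(i). The functions with compact support in a big cell generate $V$, so $\pi=V$.
\end{proof}

\subsection{Irreducibility criterion}
For $\GL_2(F)$ and $\GL_3(F)$ the following criterion is \cite[Theorem 1.1]{AH3}, and the general case is raised as a question in \cite[\S1.2]{AH}. It is an input for our main theorem, so we include a proof.

\begin{thm}\label{thm:G}
The representation $V$ of $G$ is reducible if and only if $\chi\circ\alpha^\vee$ is non-positive algebraic for some $\alpha\in\Delta$.
\end{thm}

\begin{proof}
For $\alpha\in\Delta$ let $P_\alpha=G_\alpha B$ and $V_\alpha:=(\Ind_B^{P_\alpha}\chi)^\cts$, which restricts to a principal series of $G_\alpha$. If $\chi\circ\alpha^\vee$ is non-positive algebraic, then the $\Q_p$-polynomial functions in the model of Lemma~\ref{lem:SL2} form a nonzero finite-dimensional subrepresentation of $V_\alpha$. Its induction to $G$ is a proper nonzero closed subrepresentation of $V$.

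Now suppose that no $\chi\circ\alpha^\vee$ is non-positive algebraic, and let $\pi\ne0$ be a closed subrepresentation. By Lemma~\ref{lem:orbit} its image in $\widehat V$ is dense. Given $\eps>0$, choose $f\in\pi$ with $\|f-e\|_Y\le\eps$. By \eqref{eq:sum} and Lemma~\ref{lem:norm}(ii),
\[
\limsup_n\Big\|e-\sum_{j\in J_0/J_n}j\tau^nf\Big\|\le\limsup_n\|\tau^n(e-f)\|\le R\eps,
\]
for any choice of coset representatives. So $e\in\pi$. The functions $x^{-1}j\tau^ne$ with $j\in J$, $n\ge0$ span $V(x^{-1}Hx)$. We may therefore choose a minimal $T$-stable algebraic subgroup $A\subset x^{-1}Hx$ with $V(A)\subset\pi$. By Lemma~\ref{lem:radon}, $A=\ov U\cap L_\Sigma$ for some $\Sigma\subset\Delta$.

Suppose that $\beta\in\Sigma$. As $\rho\to\infty$ on $U_{-\beta}$, we have $|\chi(\beta^\vee(\varpi_F))|>1$. Let $\ov N$ be the unipotent radical of the parabolic subgroup opposite to $P_\beta$. The group $A'':=A\cap\ov N$ is normalized by $G_\beta$, and $A=A''U_{-\beta}$. For $\varphi\in C_c^\infty(\ov N/A'')$ and $h\in V_\beta$ define
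\[
(\varphi\otimes h)(yg):=\varphi(y)h(g)\qquad(y\in\ov N,\ g\in P_\beta),
\]
and extend by zero. For $k\in G_\beta\cap K$ we have $\rho(ak)=\rho(k^{-1}ak)\to\infty$ as $a\to\infty$ in $A''$, uniformly in $k$. Hence $\varphi\otimes h$ lies in $V$ and depends continuously on $h$. The $h$ such that $\varphi\otimes h\in\pi$ for all $\varphi$ thus form a closed $G_\beta$-stable subspace of $V_\beta$. It contains $[1_{U_{-\beta}}]$, since $V(A)\subset\pi$, so it equals $V_\beta$ by Lemma~\ref{lem:SL2}. Letting $h$ run through $C_c^\infty(U_{-\beta})$ we get $V(A'')\subset\pi$, contrary to minimality. So $A=1$, and $V(1)$ generates a dense subrepresentation of $V$.
\end{proof}

\section{Restriction to lattices}

Let $\Gamma$ be a lattice in $G$. We consider the following two conditions.
\begin{itemize}
\item[(A)] Every long root $\alpha$ for which $|\chi(\alpha^\vee(\varpi_F))|$ is maximal among the long roots is positive.
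\item[(B)] We have $|\chi(\alpha^\vee(\varpi_F))|\le1$ for all $\alpha\in\Delta$. Moreover, either all these inequalities are strict or $\underline G$ is $\SL_2$ or $\SL_3$.
\end{itemize}
Our main result is the next theorem. For $\underline G=\SL_n$ it is Theorem~\ref{thm:intro}, because a principal series of $\GL_n(F)$ restricts to a principal series of $\SL_n(F)$.

\begin{thm}\label{thm:main}\
\begin{enumerate}
\item If \textup{(A)} holds, then $V|_\Gamma$ is reducible if and only if $\chi\circ\alpha^\vee$ is non-positive algebraic for some $\alpha\in\Delta$.
\item If \textup{(B)} holds, then $V|_\Gamma$ has arbitrarily long chains of closed subrepresentations.
\end{enumerate}
\end{thm}

By Theorem~\ref{thm:G}, part (i) reduces to the following statement.

\begin{prop}\label{prop:irr}
If \textup{(A)} holds and $V$ is irreducible, then $V|_\Gamma$ is irreducible.
\end{prop}

For $f\in V$ let $\res f$ be the function $u\mapsto f(uw_0)$ on $U$. Let $v_\alpha$, $\alpha\in\Delta$, be highest weight vectors of norm $1$ in the fundamental representations, for the norms given by Chevalley lattices. Then $\rho(g)=\prod_\alpha\|gv_\alpha\|^{\langle\lambda,\alpha^\vee\rangle}$ and $\|uw_0v_\alpha\|\ge1$. Under (B) we therefore have
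\begin{equation}\label{eq:res}
\rho(uw_0)\le1\quad(u\in U),\qquad\sup_U|\res f|\le\|f\|.
\end{equation}

\begin{prop}\label{prop:red}
Assume \textup{(B)} and let $m\ge1$. There are $f_1,\dots,f_m\in V$ such that the functions $\res(\gamma f_l)$ are nonzero and orthogonal for the supremum norm. Here $1\le l\le m$, and $\gamma$ runs through representatives of $\Gamma$ modulo its intersection with the centre of $G$.
\end{prop}

By \eqref{eq:res}, the closed spans of $\Gamma f_1\cup\dots\cup\Gamma f_l$ then increase strictly with $l$. This gives Theorem~\ref{thm:main}(ii). It remains to prove the two propositions.

\subsection{Unipotent orbits}
We regard $G$ as the group of $\Q_p$-points of $\Res_{F/\Q_p}\underline G$. Up to the end of \S\ref{sec:irr}, subalgebras and dimensions are taken over $\Q_p$. We use the following case of Ratner's orbit closure theorem, see also \cite{MT}.

\begin{thm}[{\cite[Theorem 2]{Rat}}]\label{thm:ratner}
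Let $\fr n\subset\fr u$ be a subalgebra and $y\in\Gamma\backslash G$. There is a closed subgroup $M\supset\exp\fr n$ of $G$ such that the closure of $y\exp\fr n$ equals $yM$ and carries an $M$-invariant probability measure.
\end{thm}

The next lemma is a standard consequence of cocompactness and of the Borel density theorem.

\begin{lem}\label{lem:ss}
In Theorem~\ref{thm:ratner}, the Lie algebra $\fr m$ of $M$ has a semisimple subalgebra $\fr s$ containing $\fr n$.
\end{lem}

\begin{proof}
After conjugating $\Gamma$, the stabilizer of $y$ in $M$ is $\Lambda:=M\cap\Gamma$. Let $\underline S$ be the Zariski closure of $\Lambda$ in $\Res_{F/\Q_p}\underline G$, and let $\fr s\subset\fr m$ be the span of $\Ad(M)\fr n$.

Realize $\underline S$ as the stabilizer of a point $o$ of a projective space. The measure on $M/\Lambda$ gives an $M$-invariant probability measure on this space whose support contains $o$. Under a unipotent one-parameter group every point of a projective space converges to a fixed point, so an invariant probability measure is carried by the fixed points. Hence every unipotent one-parameter subgroup of $M$ fixes $o$, and $\fr s\subset\Lie\underline S$. Being stable under $\Lambda$, the space $\fr s$ is an ideal of $\Lie\underline S$. It is spanned by nilpotent elements, so it suffices to show that $\underline S$ is reductive.

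Suppose that $r\ne1$ is a rational point of its unipotent radical. By \cite[Proposition 3.1]{BT} there is a parabolic subgroup of $G$ that contains $\Lambda$ and whose unipotent radical contains $r$. So there is $a\in G$ such that $a^n\gamma a^{-n}$ converges for all $\gamma\in\Lambda$, and $a^nra^{-n}\to1$. Choose $\gamma_1,\dots,\gamma_d\in\Lambda$ such that the $\Ad(\gamma_i)$ form a basis of the $\Q_p$-span of $\Ad(\Lambda)$. This span contains $\Ad(r)-1\ne0$. So the limits of the $\Ad(a^n\gamma_ia^{-n})$ are linearly dependent. But the conjugacy class of $(\gamma_1,\dots,\gamma_d)$ in $G^d$ is closed, as $\Gamma$ is discrete and cocompact. The limit tuple is therefore conjugate to the original one, a contradiction.
\end{proof}

\subsection{Limits of linear forms}
Fix a nonzero closed $\Gamma$-stable subspace $\pi\subset V$. For a continuous linear form $\mu$ on $V$ put
\[
\cZ(\mu):=\{\Gamma g\in\Gamma\backslash G\mid\mu(g^{-1}\pi)=0\}.
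\]
This set is closed, and $\cZ(\mu\circ g)=\cZ(\mu)g$. If a bounded sequence $\mu_n$ converges pointwise to $\nu$, and $y_n\in\cZ(\mu_n)$ converges to $y$, then $y\in\cZ(\nu)$.

We grade $\fr g$ by $\xi$. The graded pieces of positive degree are the root spaces in $\fr u$. For a subalgebra $\fr m\subset\fr g$, let $\fr m^+$ be the span of the top degree components of the elements of $\fr m\setminus\ov{\fr b}$. It is a graded subalgebra of $\fr u$ containing $\fr m\cap\fr g_\theta$, and
\begin{equation}\label{eq:dim}
\dim\fr m^+=\dim\fr m-\dim(\fr m\cap\ov{\fr b}).
\end{equation}
We say that a graded subalgebra $\fr n\subset\fr u$ \emph{occurs} if $\cZ(\mu)$ contains an orbit of $\exp\fr n$ for some $\mu$ with $\mu(e)\ne0$.

\begin{lem}\label{lem:limit}
Suppose that $\mu(e)\ne0$ and that $\cZ(\mu)$ contains an orbit $yM$ of a closed, possibly trivial, subgroup $M$ with Lie algebra $\fr m$.
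\begin{enumerate}
\item There is $j\in J_0$ such that $(\Ad(j^{-1})\fr m)^+$ occurs.
\item If \textup{(A)} holds, then $\fr g_\theta$ occurs.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:sum} and the ultrametric inequality there are nested cosets $j_nJ_n\subset J_0$ with $|\mu(j_n\tau^ne)|\ge|\mu(e)|$. Let $j$ be their common point and $\mu_n:=\mu\circ j\tau^n$. Then $|\mu_n(e)|\ge|\mu(e)|$, and the $\mu_n$ are bounded by Lemma~\ref{lem:norm}(ii). As $V$ is separable, $C$ is locally compact and $\Gamma\backslash G$ is compact, we have $\mu_n\to\nu$ pointwise and $yjz^n\to y'$ along a subsequence. Then $\nu(e)\ne0$. Let $M'$ be the group of all limits of convergent sequences $z^{-n}j^{-1}g_njz^n$ with $g_n\in M$. As $\cZ(\mu_n)\supset yMjz^n$, we get $\cZ(\nu)\supset y'M'$.

Let $Z\in\Ad(j^{-1})\fr m$ have top component $Z^+$ of degree $d>0$. Then $\exp(p^{nd}Z)\in j^{-1}Mj$ for large $n$, and $\Ad(z^{-n})(p^{nd}Z)\to Z^+$. The exponential map is defined, continuous and equivariant on an invariant neighbourhood of the nilpotent cone. So $\exp Z^+\in M'$. Such elements generate $\exp\big((\Ad(j^{-1})\fr m)^+\big)$, which proves (i).

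If $w\in W_\chi$, then $w\lambda$ is dominant, so $w^{-1}\theta$ maximizes $\langle\lambda,\alpha^\vee\rangle$ among the long roots $\alpha$. By (A) we have $w^{-1}\theta>0$. As $U_\theta$ is central in $U$, it follows that $uf-f$ vanishes on $Uw$ for all $u\in U_\theta$ and $f\in V$. Thus $\|uf-f\|_Y=0$, and Lemma~\ref{lem:norm}(ii) gives $\nu(uf)=\nu(f)$. Hence $y'U_\theta\subset\cZ(\nu)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:irr}}\label{sec:irr}
Suppose that $\pi\ne V$, and choose a nonzero continuous linear form $\mu_0$ that vanishes on $\pi$. As $V$ is irreducible, $\mu_0(ge)\ne0$ for some $g\in G$. We have $\Gamma g\in\cZ(\mu_0\circ g)$, so $\fr g_\theta$ occurs by Lemma~\ref{lem:limit}(ii).

Among the graded subalgebras that occur and contain $\fr g_\theta$, let $\fr n$ have maximal dimension. By Theorem~\ref{thm:ratner} and Lemma~\ref{lem:ss} there are $\mu$, $y$, a closed subgroup $M\supset\exp\fr n$ and a semisimple subalgebra $\fr s$ with
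\[
\mu(e)\ne0,\qquad yM\subset\cZ(\mu),\qquad\fr n\subset\fr s\subset\fr m.
\]
We will show that $M=G$. Then $\mu$ kills the span of $G\pi$, which is dense in $V$, and this contradicts $\mu(e)\ne0$.

Let $u\in U$ be so close to $1$ that $\mu(ue)\ne0$. Apply Lemma~\ref{lem:limit}(i) to $\mu\circ u$ and $u^{-1}Mu$. We find $v\in uJ_0$ such that $(\Ad(v^{-1})\fr m)^+$ occurs. This algebra contains $\fr g_\theta$, so its dimension is at most $\dim\fr n$. Since $\Ad(v^{-1})\fr n\subset\fr u$, we deduce from \eqref{eq:dim} that
\begin{equation}\label{eq:split}
\Ad(v^{-1})\fr m=\Ad(v^{-1})\fr n\oplus\big(\Ad(v^{-1})\fr m\cap\ov{\fr b}\big).
\end{equation}
In particular $\fr m\cap\fr u=\fr n$.

Let $h_\theta:=d\theta^\vee(1)$ and let $\fr g(i)$, $-2\le i\le2$, be the eigenspaces of $\ad h_\theta$. Recall that $\fr g(2)=\fr g_\theta$, that $\fr r:=\fr g(1)\oplus\fr g(2)$ is an ideal of $\fr b$ contained in $\fr u$, and that $\alpha\mapsto\theta-\alpha$ is an involution of the set of roots in $\fr g(1)$. By the Jacobson--Morozov theorem there is an $\fr{sl}_2$-triple $(E_+,h,E_-)$ in $\fr s$ with $0\ne E_+\in\fr g_\theta$. By Kostant's conjugacy theorem, $h$ is conjugate to $h_\theta$ under $\exp\fr r$ (see \cite[Chapter VIII, \S11]{Bou} for both results). Hence $\Ad(v^{-1})h\in h_\theta+\fr u$, and \eqref{eq:split} gives
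\begin{equation}\label{eq:h}
h-\Ad(v)h_\theta\in\fr n.
\end{equation}

Let $\alpha$ be a root in $\fr g(1)$ with $x^{-1}\alpha>0$, so that $\alpha$ is not a root of $J$. Take $u=\exp Z$ with $Z\in\fr g_\alpha$ small, and write $v=uj$. We have $\Ad(j)h_\theta=h_\theta+Z'$ with $Z'\in\fr r\cap\Lie J$, and so
\[
\Ad(v)h_\theta\equiv h_\theta-Z+Z'\pmod{\fr g_\theta}.
\]
The $\alpha$-component of $\Ad(v)h_\theta$ is therefore $-Z$, whatever $j$ is. Compare \eqref{eq:h} for this $Z$ with \eqref{eq:h} for $Z=0$. As $\fr n$ is graded, we get $Z\in\fr n$. Thus $\fr g_\alpha\subset\fr n$. By (A) we have $x^{-1}\theta>0$. So for every root $\alpha$ in $\fr g(1)$, at least one of $\fr g_\alpha$ and $\fr g_{\theta-\alpha}$ lies in $\fr n$.

Let $\fr s(i)$ be the eigenspaces of $\ad h$ on $\fr s$, and let $\kappa$ be the Killing form of $\fr s$. We have $\fr s(1)\oplus\fr s(2)=\fr s\cap\fr r=\fr n\cap\fr r$ and $\fr s(2)=\fr g_\theta$. Now $\ad E_-$ maps $\fr s(1)$ isomorphically to $\fr s(-1)$, which is dual to $\fr s(1)$ under $\kappa$. So the form
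\[
(Z_1,Z_2)\longmapsto\kappa(E_-,[Z_1,Z_2])=\kappa([E_-,Z_1],Z_2)
\]
is non-degenerate on $(\fr n\cap\fr r)/\fr g_\theta\cong\fr n\cap\fr g(1)$. It pairs $\fr n\cap\fr g_\alpha$ only with $\fr n\cap\fr g_{\theta-\alpha}$, so these two spaces have the same dimension. Together with the previous paragraph this gives $\fr r\subset\fr n$.

Hence $\fr s$ contains the positive eigenspaces of $\ad h$ on $\fr g$. Applying $\ad E_-$, we see that it also contains the negative ones. These spaces generate a nonzero ideal of the simple Lie algebra $\fr g$. Therefore $\fr m=\fr g$ and $\fr n=\fr u$, that is, $M$ is an open subgroup containing $U$. For $\alpha\in\Delta$, the group $G_\alpha$ is generated by $U_\alpha$ and any nontrivial element of $U_{-\alpha}$. So $M=G$.\qed

\subsection{Difference operators}
We assume (B) from now on. Then $x=w_0$, $J=U$ and $H=1$. For $n\ge0$ the vector $\tau^ne$ has norm $1$ and support $U_nw_0B$, and $\res(\tau^ne)=1_{U_n}$.

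The group $B$ acts on $U\cong Uw_0B/B$ by $(ut)\cdot u':=utu't^{-1}$, and hence on functions on $U$. We have $\res(bf)=\chi_{w_0}(b)\,b\cdot\res f$. Let $\delta(b)$ be the volume of $b\cdot U_0$, where $U_0$ has volume $1$. For $k\in K$ let $\varphi_{k,n}$ be the reduction of $\res(k\tau^ne)$ modulo the maximal ideal of $\mathcal O_C$, which makes sense by \eqref{eq:res}.

Choose $1\ne u_\alpha\in U_\alpha$ for $\alpha\in\Delta$. These elements generate a torsion-free nilpotent group, whose group algebra over $\Fp$ is a noetherian domain. In such a ring finitely many nonzero left ideals have nonzero intersection. So we can choose
\begin{equation}\label{eq:D}
0\ne D=\sum_ud_u\,u\in\bigcap_{\alpha\in\Delta}\Fp[U](u_\alpha-1).
\end{equation}
We translate $D$ on the left, and then conjugate $D$ and the $u_\alpha$ by a negative power of $z$, so that the support of $D$ meets $U_0$ exactly in $\{1\}$. For a function $\varphi$ on $U$ with values in the residue field of $C$, put $D_n(\varphi):=\sum_ud_u\varphi(z^nuz^{-n})$. Then $D_n(1_{U_n})\ne0$.

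\begin{lem}\label{lem:small}
Let $\underline G$ be $\SL_2$ or $\SL_3$. There is $R$ with the following property. If $k\in K$ and $\varphi$ is the reduction of an $\mathcal O_C$-valued multiple of $\res(ke)$, then $D_0(b\cdot\varphi)=0$ for all $b\in B$ with $\delta(b)>R$.
\end{lem}

\begin{proof}
Consider $\SL_3$, with standard basis $\epsilon_1,\epsilon_2,\epsilon_3$ of $F^3$. The value $e(g)$ depends only on $v=g\epsilon_1$ and $v'=g\epsilon_1\wedge g\epsilon_2$. It is zero unless the $\epsilon_3$-coordinate of $v$ and the $\epsilon_2\wedge\epsilon_3$-coordinate of $v'$ have maximal size, and then it is a product of characters of these two coordinates, up to sign. So if $v$ and $v'$ are changed by vectors of strictly smaller norm, then $e(g)$ is multiplied by a principal unit. The same holds for $ke$.

Let $u\in U$ have entries $u_{ij}$. For $g=uw_0$ the two vectors are, up to signs and order of coordinates,
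\[
v=(u_{13},u_{23},1),\qquad v'=(1,-u_{12},u_{12}u_{23}-u_{13}).
\]
Put $N_1(u):=\max(1,|u_{12}|_F)$ and $N_2(u):=\max(1,|u_{23}|_F)$. Multiplying $u$ on the right by $1+sE_{12}$ fixes $v$ and adds $s(0,-1,u_{23})$ to $v'$. Multiplying it by $1+sE_{23}$ fixes $v'$ and adds $s(u_{12},1,0)$ to $v$. Hence the first operation preserves $\varphi(u)$ if $|s|_FN_2(u)<N_1(u)$, and the second one does if $|s|_FN_1(u)<N_2(u)$.

Write $b^{-1}=u't$ with $u'\in U$, $t\in T$. By \eqref{eq:D}, for each $i\in\{1,2\}$ the number $D_0(b\cdot\varphi)$ is a linear combination of differences $\varphi(u\,tu_{\alpha_i}t^{-1})-\varphi(u)$. Here $u$ runs through $S:=u'tS_0t^{-1}$ for a fixed finite set $S_0$. For a suitable constant $R_0$, the number $r_i:=R_0|\alpha_i(t)|_F$ bounds both the variation of $u_{i,i+1}$ on $S$ and the off-diagonal entry of $tu_{\alpha_i}t^{-1}$. If $\delta(b)=|\alpha_1\alpha_2(t)|_F^{-2}$ is large, then $r_1r_2<1$. By symmetry we may assume that $r_1<1$, so that $N_1$ is constant on $S$.

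If $r_1N_2<N_1$ on all of $S$, then the differences for $i=1$ vanish. Otherwise $\max_SN_2\ge N_1/r_1>r_2N_1\ge r_2$. Then $N_2$ is constant on $S$ and greater than $r_2N_1$, so the differences for $i=2$ vanish.

For $\SL_2$ there is only the vector $v=(u_{12},1)$. So $\varphi$ is invariant under translation by $\varpi_F\mathcal O_F$, and the claim follows from \eqref{eq:D}.
\end{proof}

\begin{lem}\label{lem:isolate}
There is a compact set $\mathcal C\subset B$ such that the following holds for all large $n$.
\begin{enumerate}
\item If $k\in\ov B\cap K$, then $D_n(\varphi_{k,n})\ne0$.
\item If $k\in K$, $b\in B$, $\delta(b)\ge1$ and $D_n(b\cdot\varphi_{k,n})\ne0$, then $b\in\mathcal C$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k=b_1\ov u$, with $b_1\in B$ and $\ov u\in\ov U$, run through a compact subset of $K\cap B\ov U$. Then $k\tau^ne=b_1\tau^n(z^{-n}\ov uz^n)e$ and $z^{-n}\ov uz^n\to1$. As the $\tau^n$ are bounded, $\|k\tau^ne-b_1\tau^ne\|\to0$ uniformly in $k$. So for large $n$,
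\begin{equation}\label{eq:box}
\varphi_{k,n}\text{ is the reduction of }\chi_{w_0}(b_1)1_{b_1\cdot U_n}.
\end{equation}
This proves (i).

We claim that in (ii) the element $k$ lies in a fixed compact subset of $B\ov U$ once $n$ is large. First suppose that the inequalities in (B) are strict. Then $Y=Uw_0B/B$, and $\{uw_0B\mid\rho(uw_0)=1\}$ is compact by Lemma~\ref{lem:norm}(i). As $\varphi_{k,n}\ne0$, this set meets $kU_nw_0B/B$, and the claim follows.

Now let $\underline G$ be $\SL_2$ or $\SL_3$, and write $kz^n=b'k'$ with $b'\in B$, $k'\in K$. Then $\varphi_{k,n}=b'\cdot\varphi$ for a function $\varphi$ as in Lemma~\ref{lem:small}, and $D_n(b\cdot\varphi_{k,n})=D_0(z^{-n}bb'\cdot\varphi)$. That lemma gives $\delta(b')\le R\,\delta(z)^n$. Let $\omega$ be a generator of norm $1$ of the line $\bigwedge^d_F\fr u\subset\bigwedge^d_F\fr g$, where $d=\dim_F\fr u$ and the norm comes from a Chevalley basis. Then
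\[
\|z^{-n}k^{-1}\omega\|=\delta(b')^{-1}\ge R^{-1}\delta(z)^{-n}.
\]
The element $z^{-1}$ expands $\omega$ by $\delta(z)^{-1}$, and all other weight spaces by strictly less. So for large $n$ the coefficient of $\omega$ in $k^{-1}\omega$ has absolute value at least $R^{-1}$. This coefficient vanishes for $k\notin B\ov U$, and the claim follows again.

So \eqref{eq:box} applies with $b_1$ in a fixed compact set. Write $z^{-n}bb_1z^n=ut$ with $u\in U$, $t\in T$. Then $D_0$ does not kill the characteristic function of $utU_0t^{-1}$. By \eqref{eq:D}, no $u_\alpha$ lies in $tU_0t^{-1}$. So the numbers $|\alpha(t)|_F$, $\alpha\in\Delta$, are bounded above. As $\delta(t)\ge\delta(b_1)$, they are also bounded away from $0$, and $t$ stays in a compact set. So does $u$, because $utU_0t^{-1}$ meets the support of $D$. Conjugation by $z^n$ contracts $U$, so $bb_1$ and $b$ stay in compact sets independent of $n$.
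\end{proof}

\subsection{Proof of Proposition~\ref{prop:red}}
Let $K'$ be an open normal subgroup of $K$ with $K'w_0B\subset U_0w_0B$. Choose points $y_i=k_iw_0B$, $k_i\in K$, indexed by a disjoint union of finite sets $I_1,\dots,I_m$, such that
\begin{itemize}
\item for each $l$, every $K'$-orbit in $X$ contains some $y_i$ with $i\in I_l$;
\item if $\gamma\in\Gamma$ and $\gamma y_{i'}=y_i$, then $i=i'$ and $\gamma$ is central in $G$.
\end{itemize}
This is possible by Baire's theorem, since $\Gamma$ is countable and the fixed points of a non-central element are nowhere dense. For a large integer $n$ put
\[
f_l:=\sum_{i\in I_l}k_i\tau^ne.
\]

For $\gamma\in\Gamma$ write $\gamma=b_\gamma k_\gamma$ with $b_\gamma\in B$, $k_\gamma\in K$. The function $\chi_{w_0}(b_\gamma)^{-1}\res(\gamma k_i\tau^ne)$ is $\mathcal O_C$-valued, and we let $\Phi_{\gamma,i}$ be its reduction. For any decomposition $\gamma k_i=bk$ with $b\in B$, $k\in K$, we have $\delta(b)=\delta(b_\gamma)$, and $\Phi_{\gamma,i}$ is $b\cdot\varphi_{k,n}$ times a nonzero constant. It suffices to show that the sums $\sum_{i\in I_l}\Phi_{\gamma,i}$ are linearly independent.

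Suppose that there is a nontrivial relation. Among the pairs $(\gamma,l)$ that appear in it, choose one with $\delta(b_\gamma)$ minimal. There is $i\in I_l$ with $k_\gamma y_i\in U_0w_0B/B$, so we can write $\gamma k_i=bk$ with $k\in\ov B\cap K$. By Lemma~\ref{lem:isolate}(i), the linear form $\Phi\mapsto D_n(b^{-1}\cdot\Phi)$ does not vanish on $\Phi_{\gamma,i}$. Hence it does not vanish on some other term $\Phi_{\gamma',i'}$ of the relation.

Write $\gamma'k_{i'}=b'k'$. As $\delta(b^{-1}b')\ge1$, Lemma~\ref{lem:isolate}(ii) gives $b^{-1}b'\in\mathcal C$. So $\gamma^{-1}\gamma'$ lies in the finite set $\Gamma\cap K\mathcal CK$, which does not depend on $n$. Choose $r$ such that $D$ is supported in $U_{-r}$. Comparing supports, and using $\gamma^{-1}b=k_ik^{-1}$, we see that the sets
\[
k_ik^{-1}U_{n-r}w_0B/B\qquad\text{and}\qquad\gamma^{-1}\gamma'k_{i'}U_nw_0B/B
\]
meet. As $n\to\infty$ they shrink to $y_i$ and to $\gamma^{-1}\gamma'y_{i'}$, uniformly in all choices. If $n$ was chosen large enough, these two points coincide. Then $i=i'$ and $\gamma^{-1}\gamma'$ is central, so $(\gamma',i')=(\gamma,i)$. This is a contradiction.\qed

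\end{document}
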